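\documentclass[a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\us}{\underline{s}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title[Betti numbers of affine Deligne-Lusztig varieties]{The Betti numbers of affine Deligne-Lusztig varieties at parahoric level}
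\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We refine the dimension formula for affine Deligne-Lusztig varieties to a formula for all $J_b(F)$-equivariant Betti numbers with coefficients in intersection complexes. It holds for every reductive group and every parahoric subgroup, after a generic unramified twist if $b$ is not basic. For basic $b$ in equal characteristic we also show that all classes come from the Schubert variety.
\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a non-archimedean local field whose residue field $k$ has $q$ elements and characteristic $p$. We write $L$ for the completed maximal unramified extension of $F$, $\sigma$ for its Frobenius, and $t$ for a uniformizer. Let $G$ be any connected reductive group over $F$. Choose a maximal $L$-split torus $A$, defined over $F$, whose apartment $E$ in the reduced building of $G(L)$ contains a $\sigma$-stable alcove $\fa$. Let $I$ be the Iwahori subgroup of $\fa$, let $\tW$ be the Iwahori-Weyl group, and let $G(L)^0$ be the subgroup generated by the parahoric subgroups.

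Let $K\supseteq I$ be a $\sigma$-stable parahoric subgroup with Weyl group $W_K$. For $b\in G(L)$ and $w\in W_K\backslash\tW/W_K$ one has the affine Deligne-Lusztig variety
$$X_w(b)=\{g\in G(L)/K\mid g^{-1}b\sigma(g)\in KwK\}$$
and its closed version $X_{\leq w}(b)=\bigcup_{v\leq w}X_v(b)$. The group $J=J_b(F)=\{g\mid g^{-1}b\sigma(g)=b\}$ acts on both. Let $\nu$ be the dominant Newton point of $b$, and $2\rho$ the sum of the positive roots. If $G$ is split and $K=G(\mathcal{O}_L)$, then $w$ is a dominant coweight $\mu$, and a nonempty $X_\mu(b)$ satisfies
\begin{equation}\label{dim}
\dim X_\mu(b)=\langle\rho,\mu-\nu\rangle-\tfrac12\,\mathrm{def}_G(b)
\end{equation}
by \cite{GHKR} and \cite{V1}. This gives the highest degree in which $J\backslash X_\mu(b)$ has cohomology. We compute the cohomology in all degrees, for all $G$ and $K$.

The answer involves the following cells. Fix a point $o\in\fa$. For $u\in\tW$ and $0<\eps\leq1$ let $z_u(\eps)\in E$ be the unique solution of
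$$z=(1-\eps)\,(u\sigma)^{-1}(z)+\eps\,o.$$
Let $I_u$ be the group of elements of $G(L)^0$ that fix $z_u(\eps)$ for all sufficiently small $\eps$, and let $C_u=I_uuI/I$. We put
$$Q_{w,b}(\bq)=\frac{\bq^{-\langle2\rho,\nu\rangle}}{|K/I|}\sum_{u\in\tW\cap[b]}|C_u\cap KwK/I|.$$
Here $\tW\cap[b]$ is the set of elements whose lifts are $\sigma$-conjugate to $b$, and $|Y|$ is the polynomial in $\bq$ that counts the points of $Y$. The sum is finite, and can be written in terms of structure constants of the Iwahori-Hecke algebra (Remark \ref{remhecke}).

Let $\ell\neq p$ be a prime. Let $IC_w$ be the intersection complex of the Schubert variety $S_w=\overline{KwK/K}$, normalized to be $\Ql$ in degree $0$ on the open orbit. Its stalks are given by the Kazhdan-Lusztig polynomials $P_{v,w}$. We also write $IC_w$ for its pullback to $X_{\leq w}(b)$ under $g\mapsto g^{-1}b\sigma(g)$. Let $\mathfrak n\subset\mathrm{Lie}\,G_L$ be the part on which $b\sigma$ has positive slopes. For $a\in\overline{\mathbb Z}_\ell^\times$ let $\chi_a$ be the character $j\mapsto a^{v_t(\det(j|\mathfrak n))}$ of $J$. It is trivial if $b$ is basic. By the cohomology of $J\backslash X$ we mean the $J$-equivariant cohomology of $X$.

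\begin{thm}\label{main}
Let $G$, $K$, $b$ and $w$ be arbitrary.
\begin{enumerate}
\item $Q_{w,b}$ is a polynomial, and it is zero if and only if $X_w(b)$ is empty. Otherwise its degree is $\dim X_w(b)$, and its leading coefficient is the number of $J$-orbits of top-dimensional irreducible components.
\item For all but finitely many $a$, and hence for $\chi_a=1$ if $b$ is basic, the cohomology $H^*(J\backslash X_{\leq w}(b),IC_w\otimes\chi_a)$ vanishes in odd degrees, and
$$\sum_i\dim H^{2i}(J\backslash X_{\leq w}(b),IC_w\otimes\chi_a)\,\bq^i=\sum_{v\leq w}P_{v,w}(\bq)\,Q_{v,b}(\bq).$$
\item If $b$ is basic and $F=k((t))$, then the pullback
$$H^*_K(S_w,IC_w)\longrightarrow H^*(J\backslash X_{\leq w}(b),IC_w)$$
is surjective.
\end{enumerate}
\end{thm}

Formula (\ref{dim}) goes back to a conjecture of Rapoport \cite{Ra}. G\"ortz, Haines, Kottwitz, and Reuman \cite{GHKR} reduced it to superbasic elements of $GL_h$, and Viehmann \cite{V1} settled that case by means of extended semi-modules. Hamacher \cite{Ha} and Zhu \cite{Zh} extended the formula to unramified groups and to mixed characteristic. In that setting the top Betti number is a weight multiplicity of the dual group, by a conjecture of Chen and Zhu proved in \cite{ZZ} and \cite{Ni}. All Betti numbers are computed in \cite{V2} and \cite{HV1} when $K$ is hyperspecial, $\mu$ is minuscule and $b$ is superbasic, using a paving by affine spaces. For $K=I$, He \cite{He1} expresses the dimension through class polynomials, which are defined recursively, and he counts points in this way for superbasic elements of $PGL_h$. See \cite{Sa} for recent work on irreducible components at this level. Part (1) is thus a non-recursive counterpart of He's theorem, and the main content of Theorem \ref{main} lies in (2) and (3). We neither use nor rederive the closed expression (\ref{dim}) for the degree of $Q_{\mu,b}$.

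The proof runs as follows. For basic $b$ we attach to each point the nearest fixed point of $b\sigma$ in the building. This is modelled on the instability stratification \cite{Ki}, and is related to the $J$-stratification of \cite{CV}. The strata fibre over period domains for finite reductive groups \cite{DOR}, and we must show that the invariant cohomology of these, with coefficients in intersection complexes, is even. For constant coefficients this follows from Orlik's computation \cite{Or}. In general we need sufficiently many independent cycles on the complement of the period domain. We construct them by folding galleries, and we prove independence by computing their intersection numbers modulo $p$. Non-basic $b$ are then treated by the Iwasawa decomposition, as in \cite[\S5]{GHKR}.

For superbasic elements of $GL_h$ the theorem computes the ordinary cohomology (Corollary \ref{corsb}). For non-basic $b$ the twist in (2) cannot be omitted (Example \ref{exnode}). We do not determine the exceptional values of $a$, and we do not prove (3) in mixed characteristic.

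\section{Notation and conventions}\label{secnot}

If $F$ has characteristic $0$, affine flag varieties are ind-perfect schemes \cite{Zh}, \cite{BS}, and their geometric properties are meant up to perfection. This does not affect \'etale cohomology.

By \cite{HV2}, the scheme $X=X_{\leq w}(b)$ is locally of finite type and is covered by the $J$-translates of a projective subscheme. Let $j:Y\to X$ be $J$-stable and locally closed, and let $\mathcal E$ be an equivariant complex on $Y$. We denote by $H_c^*(J\backslash Y,\mathcal E)$ the continuous equivariant cohomology of $j_!\mathcal E$, and we omit the index $c$ if $Y$ is closed. The usual graph argument shows that any other equivariant compactification of $Y$ modulo $J$ gives the same groups, so they are compatible with direct images with proper support. We use the same notation for open subgroups of $J$. If $Y=J\times^{J'}Y'$ with $J'$ compact open and $Y'$ of finite type, Shapiro's lemma gives
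\begin{equation}\label{shapiro}
H^*_c(J\backslash Y,\mathcal E)=H_c^*(Y',\mathcal E)^{J'}.
\end{equation}
By noetherian induction, every $Y$ has a finite filtration by closed $J$-stable subsets with strata of this form.

All objects will be defined over a finite extension of $k$, and all complexes are mixed. The weight polynomial
$$\wt(J\backslash Y,\mathcal E)=\sum_{i,n}(-1)^i\dim\mathrm{gr}^W_nH^i_c(J\backslash Y,\mathcal E)\,\bq^{n/2}$$
is additive in $Y$ and $\mathcal E$. For constant coefficients, (\ref{shapiro}) shows that its degree is $\dim Y$ and that its leading coefficient counts the orbits of top-dimensional components. For a variety $Y$ we write $|Y|=\wt(Y,\Ql)$. We call a graded Frobenius module \emph{pure} if it vanishes in odd degrees and has weight $i$ in degree $i$. Purity passes to extensions and subquotients, and for pure cohomology $\wt$ is the Poincar\'e polynomial.

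We treat loop groups and finite reductive groups simultaneously.

\begin{definition}
A \emph{datum} $(\bG,\Phi,o)$ consists of a group $\bG$ with a Frobenius $\Phi$, acting isometrically on a Euclidean building $\cB$, and a point $o\in\cB$. It is of one of two kinds.
\begin{enumerate}
\item \emph{Affine:} $\bG=H(L)^0$ for a connected reductive group $H$ over $F$, and $\cB$ is the reduced building of $H(L)$.
\item \emph{Finite:} $\bG=H(\overline k)$ for a connected reductive group $H$ over $k$. Here $\cB$ is the product of the cone over the spherical building with a Euclidean vector space, on which $\bG$ acts trivially and $\Phi$ linearly. Its origin is denoted by $0$.
\end{enumerate}
We fix a $\Phi$-stable apartment $E$ and a $\Phi$-stable open chamber $\fa\subset E$, and we require $o\in\fa$. The point $o$ need not be fixed by $\Phi$. The datum is \emph{algebraic} if it is finite or if $F=k((t))$.
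\end{definition}

Let $\bW$ be the reflection group of $E$. For $y\in\cB$ let $\bG_y$ be its stabilizer, which is connected. If $z\in E$ is regular, that is on no wall, we write $\bB_z$ for $\bG_z$. Put $\bB=\bB_o$, $\bX=\bG/\bB$ and $\bJ=\bG^\Phi$. We view elements of $\bW$ as points of $\bX$. The closure $\overline\fa$ is a strict fundamental domain for $\bG$. By Lang's theorem, $\overline\fa^\Phi$ is one for the action of $\bJ$ on $\cB^\Phi$.

A \emph{kernel} is a $\bB$-equivariant complex $\cF$ on $\bX$ with bounded support. We also regard it as a $\bG$-equivariant complex $\cF(x,x')$ on $\bX\times\bX$, and we write $\cF_\Phi$ for its pullback under $x\mapsto(x,\Phi x)$. The cohomology sheaves of a kernel are constant on each Schubert cell. Hence all weight polynomials formed with $\cF$ or $\cF_\Phi$ depend linearly on those of the stalks of $\cF$.

Let $\us=(s_1,\dots,s_n)$ be any word in the simple reflections. A \emph{gallery of type $\us$} is a sequence $x_0,\dots,x_n$ in $\bX$ such that $x_{i-1}$ and $x_i$ lie on a common $s_i$-line, that is on a fibre of $\bX\to\bG/(\bB\cup\bB s_i\bB)$. The galleries with $x_0=1$ form the Bott-Samelson variety $Z_{\us}$, see \cite{Ri} for the affine case. It is a tower of $\mathbb P^1$-bundles with sections $D_i=\{x_{i-1}=x_i\}$. For an algebraic datum, the $D_i$ therefore generate the integral Chow ring of $Z_{\us}$, and the intersection pairing is unimodular. Let $\cF_{\us}$ be the direct image of $\Ql$ under $x_n:Z_{\us}\to\bX$. A kernel is \emph{standard} if it is a successive extension of kernels $\cF_{\us}[-2i](-i)$. By base change, $(\cF_{\us})_\Phi$ is the direct image of $\Ql$ under $x_0$ from
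$$X_{\us}=\{\text{galleries of type }\us\text{ with }x_n=\Phi(x_0)\}.$$

\begin{lemma}\label{lemfin}
For a finite datum, $H^*(\bJ\backslash X_{\us})$ is pure with Poincar\'e polynomial $(1+\bq)^n$.
\end{lemma}
\begin{proof}
Let $X_v$ be the Deligne-Lusztig variety of $v\in\bW$, and let $\mathbf U$ be the unipotent radical of $\bB$. The stack $[\bJ\backslash X_v]$ is the quotient of $\bB v\bB$ by $\Phi$-conjugation under $\bB$. The double coset is an affine space bundle of rank $\ell(v)+\dim\mathbf U$ over a torus. On this torus $\bB$ acts transitively, and the stabilizers have identity component $\mathbf U$. Thus $\wt(\bJ\backslash X_v,\Ql)=\bq^{\ell(v)}$, and by linearity $\wt(\bJ\backslash X_{\us},\Ql)=|Z_{\us}|=(1+\bq)^n$. Purity follows since $X_{\us}$ is smooth and projective \cite[\S9]{DL}.
\end{proof}

\section{Foldings}\label{secfold}

Fix a datum. Let $\theta$ be an isometry of $E$ and let $o'\in E$ be regular. Except in the proof of Proposition \ref{propcyc} we take $(\theta,o')=(\Phi^{-1},o)$. For $u\in\bW$ and $0<\eps\leq1$ let $z_u(\eps)$ be the fixed point of the contraction
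$$z\mapsto(1-\eps)\,\theta u^{-1}(z)+\eps\,o'.$$
It is a rational function of $\eps$ with $z_u(1)=o'$, so it meets each wall for only finitely many $\eps$. Write $\theta u^{-1}$ as the commuting product of a translation by a vector $\eta$ and an isometry with fixed points. Let $y$ be the projection of $o'$ to the fixed space of the latter. Solving the equation along and across this space gives
\begin{equation}\label{expansion}
z_u(\eps)=(\eps^{-1}-1)\,\eta+y+O(\eps).
\end{equation}

\begin{definition}
We call $u$ \emph{basic} if $\eta=0$. In this case $z_u(0):=y$ is the fixed point of $\theta u^{-1}$ nearest to $o'$. For small $\eps>0$ the point $z_u(\eps)$ stays in one chamber, whose closure contains $z_u(0)$. We put $C_u=\bB_{z_u(\eps)}u\bB/\bB$.
\end{definition}

Fix a word $\us$ of length $n$. A \emph{subexpression} is a sequence $\gamma=(\gamma_i)$ with $\gamma_i\in\{1,s_i\}$. Put $u_i=\gamma_1\dotsm\gamma_i$ and $u(\gamma)=u_n$. Choose a sufficiently small $\eps$ for which all points $z_\gamma=z_{u(\gamma)}(\eps)$ are regular. Let $\Sigma_\gamma$ be the set of $i$ such that the wall of $s_i$ separates $u_i^{-1}z_\gamma$ from $\fa$, and let
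$$C_\gamma=\{(x_i)\in Z_{\us}\mid x_i\in\bB_{z_\gamma}u_i\bB/\bB\text{ for all }i\}.$$
The $s_i$-line through a point in the $\bB_{z_\gamma}$-orbit of $u_{i-1}$ meets two orbits, those of $u_i$ and $u_is_i$. The orbit whose chamber is nearer to $z_\gamma$ maps isomorphically onto its image in the space of $s_i$-lines. The other orbit contains the remaining affine line. Hence $C_\gamma$ is built in $n$ steps, and step $i$ is an $\mathbb A^1$-bundle if $i\in\Sigma_\gamma$ and an isomorphism otherwise. For basic $u$ we obtain
\begin{equation}\label{cellcount}
\wt(C_u,\cF_{\us})=\sum_{u(\gamma)=u}\bq^{\#\Sigma_\gamma}.
\end{equation}

\begin{prop}\label{propfold}
\begin{enumerate}
\item The map $\gamma\mapsto\Sigma_\gamma$ is a bijection onto the set of subsets of $\{1,\dots,n\}$.
\item For an algebraic datum, the closures $\overline{C}_\gamma$ form a $\mathbb Z$-basis of $CH_*(Z_{\us})$.
\end{enumerate}
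\end{prop}
\begin{proof}
(1) Given a subset $\Sigma$, let $\psi_i$ fold $E$ along the wall of $s_i$, onto the side containing $\fa$ if $i\notin\Sigma$ and onto the other side if $i\in\Sigma$. The map $\psi_\Sigma=\psi_n\dotsm\psi_1$ does not increase distances. If $\Sigma_\gamma=\Sigma$, then $\psi_i\dotsm\psi_1(z_\gamma)=u_i^{-1}z_\gamma$ for all $i$. So $z_\gamma$ is the unique fixed point of the contraction $(1-\eps)\theta\psi_\Sigma+\eps o'$, and is determined by $\Sigma$. As $z_\gamma$ is regular, the same equations then determine all $u_i$. The map is therefore injective, and both sets have $2^n$ elements.

(2) Let $Z_n\to\dots\to Z_0$ be the tower. For each $\Sigma$ we now have one subvariety of $Z_n$ with the following property. Its image in $Z_i$ is the full preimage of its image in $Z_{i-1}$ if $i\in\Sigma$, and is birational to that image otherwise. Every such family is a basis. This follows by induction on $n$ from the exact sequence
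$$0\to CH_*(Z_{n-1})\to CH_*(Z_n)\to CH_*(Z_{n-1})\to0$$
given by pullback and pushforward, applied to the members with $n\in\Sigma$ and with $n\notin\Sigma$, respectively.
\end{proof}

\begin{remark}
Similar perturbed fixed point equations underlie the tilings of \cite{Me}. Bijections as in (1) are known in the theory of linear complementarity problems \cite{SW}.
\end{remark}

\section{The decomposition of the affine Deligne-Lusztig variety}\label{secdec}

For $x=g\bB\in\bX$ put $o_x=g(o)$. The set $\cB^\Phi$ is nonempty, closed and convex, so it contains a unique point nearest to $o_x$. Let $\delta(x)$ be its distance from $o_x$, and let $\bX^{\leq R}=\{x\mid\delta(x)\leq R\}$. For a finite datum, let $\bX^{ss}$ be the set of $x$ whose nearest point is $0$. These are the $x$ for which $\delta(x)$ equals its upper bound $\|o\|$. Thus $\bX^{ss}$ is either empty or a period domain.

Let $y\in\overline\fa^\Phi$, with stabilizer $\bW_y$ in $\bW$, and let $r\in\bW$ be minimal in $\bW_yr$. We call $(y,r)$ a \emph{pair}, and $d(r(o),y)$ its \emph{size}. Let $\overline\bG$ be the reductive quotient of $\bG_y$. It acts on the tangent cone of $\cB$ at $y$, and $(\overline\bG,\Phi,r(o)-y)$ is a finite datum. We mark its objects by a bar. The orbit $O_r=\bG_yr\bB/\bB$ has the projection $\pi:O_r\to\overline\bX$, $gr\mapsto\overline g$. To a kernel $\cF$ we attach the kernel
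$$\overline\cF=\pi_!\bigl(\cF(r,\cdot)|_{O_{\Phi(r)}}\bigr)$$
on $\overline\bX$. Its equivariance comes from the stabilizer of $r$ in $\bG_y$, which is an extension of $\overline\bB$ by a connected pro-unipotent group.

\begin{lemma}\label{lemres}
\begin{enumerate}
\item If $\cF$ is standard, then so is $\overline\cF$.
\item Let $Y\subseteq\overline\bX$ be locally closed and $\overline\bJ$-stable, with preimage $\pi^{-1}Y$ in $O_r$. Then
$H^*_c(\pi^{-1}Y,\cF_\Phi)^{\bG_y^\Phi}\cong H^*_c(\overline\bJ\backslash Y,\overline\cF_\Phi)$.
\item For each basic $u\in\bW$ there is a unique pair with $z_u(0)=r^{-1}(y)$. For a given pair, $u\mapsto\overline u=ru\Phi(r)^{-1}$ is a bijection from the set of these $u$ onto the set of $\overline u\in\bW_y$ with $z_{\overline u}(0)=0$. Moreover $\wt(C_u,\cF)=\wt(C_{\overline u},\overline\cF)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume $\cF=\cF_{\us}$, and we argue as in \cite{De}. Stratify the variety of galleries starting at $r$ by the orbits $O_{r_i}$ containing the $x_i$, with $r_i$ minimal. Consider the wall between the chambers of $r_{i-1}$ and $r_{i-1}s_i$. If it contains $y$, then $r_{i-1}s_i=s'r_{i-1}$ for a simple reflection $s'\in\bW_y$. In that case the $s_i$-line through $x_{i-1}$ lies in $O_{r_{i-1}}$, and $\pi$ maps it isomorphically onto an $s'$-line. Otherwise $r_{i-1}s_i$ is again minimal. The line is then divided by two orbits into a point and an affine line, and $\pi$ takes the value $\pi(x_{i-1})$ on both. So every stratum is equivariantly an iterated $\mathbb A^1$-bundle over a Bott-Samelson variety of $\overline\bG$.

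(2) Let $H$ be the quotient of $\bG_y$ by a congruence subgroup that acts trivially on $O_r$ and $O_{\Phi(r)}$. In the finite case let $H=\bG_y$. Let $H_r\subseteq H$ be the stabilizer of $r$. The kernel of $H_r\to\overline\bB$ is connected and unipotent, say of dimension $e$, and the same holds for $H_{\Phi(r)}=\Phi(H_r)$. The Lang map identifies $[H^\Phi\backslash O_r]$ with the quotient $[H/H_r]$ for $\Phi$-conjugation. It identifies $\cF_\Phi$ with the complex $\mathcal G(h)=\cF(r,h\Phi(r))$. In these terms $\pi$ is the composite
$$[H/H_r]\longrightarrow[\overline\bG/H_r]\longrightarrow[\overline\bG/\overline\bB]=[\overline\bJ\backslash\overline\bX].$$
As $H\to O_{\Phi(r)}\times_{\overline\bX}\overline\bG$ is an affine space bundle of rank $e$, the direct image of $\mathcal G$ with proper support under the first map is the pullback of $\overline\cF_\Phi[-2e](-e)$. The second map is a gerbe for a connected unipotent group of dimension $e$, so its direct image removes this shift and twist.

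(3) Write $z_u(0)=r^{-1}(y)$ with $y\in\overline\fa$ and $r$ minimal. This point is fixed by $u\Phi$, so $\overline u\Phi(y)=y$. Since $\overline\fa$ is a fundamental domain, $\Phi(y)=y$ and $\overline u\in\bW_y$. Conversely, let $\overline u\in\bW_y$ be arbitrary. Applying $r$ to the equation for $z_u(\eps)$ gives $r(z_u(\eps))=y+z_{\overline u}(\eps)$. This yields the bijection. If $z_{\overline u}(0)=0$, it also shows that $r\bB_{z_u(\eps)}r^{-1}$ is the preimage in $\bG_y$ of $\overline\bB_{z_{\overline u}(\eps)}$. Hence $rC_u$ is the preimage of $C_{\overline u}$ in $O_{\Phi(r)}$.
\end{proof}

We call a pair \emph{relevant} if $r(o)-y$ is orthogonal to all vectors fixed by $\bW_y$ and $\Phi$. For any other pair, $\overline\bX^{ss}$ is empty and no $\overline u$ satisfies $z_{\overline u}(0)=0$. In a relevant pair, $y$ is determined by $r$ and the facet of $y$. So there are only finitely many relevant pairs of size at most $R$.

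\begin{prop}\label{propstrat}
The set $\bX^{\leq R}$ is closed. It has a finite filtration by closed $\bJ$-stable subsets whose strata are the schemes $\bJ\times^{\bG_y^\Phi}\pi^{-1}(\overline\bX^{ss})$, one for each relevant pair $(y,r)$ of size at most $R$.
\end{prop}
\begin{proof}
Let $(y,r)$ be a pair and $x\in O_r$. The point of $\cB^\Phi$ nearest to $o_x$ is $y$ if and only if no $\Phi$-fixed direction at $y$ makes an acute angle with the segment from $y$ to $o_x$. This segment defines the point $\overline o_{\pi(x)}$ of the tangent cone. So the condition says that $\pi(x)\in\overline\bX^{ss}$. This gives the decomposition on points.

For $y\in\overline\fa$, the function $v\mapsto d(v(o),y)$ on $\bW$ is weakly increasing for the Bruhat order. Hence the ball $\{x\mid d(o_x,y)\leq R\}$ is closed and projective. The set $\bX^{\leq R}$ is the union of the $\bJ$-translates of finitely many such balls. This union is locally finite, because bounded subsets of $\bJ$ are relatively compact. So $\bX^{\leq R}$ is closed.

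We first filter it by the finitely many values of $\delta$. On a level set of $\delta$, the locus with a given nearest point is the intersection with a ball. These loci are thus closed, disjoint and locally finite, hence also open. Finally we filter each of them by the orbits $O_r$.
\end{proof}

\section{Intersection numbers}

Let $X_{\us}^{\leq R}\subseteq X_{\us}$ be the preimage of $\bX^{\leq R}$. Let $\bW^{\leq R}$ be the set of basic $u$ with $d(o,z_u(0))\leq R$, and let $n_R$ be the number of subexpressions $\gamma$ of $\us$ with $u(\gamma)\in\bW^{\leq R}$. The equation $x_{i-1}=x_i$ defines a $\bG$-invariant divisor on the space of all galleries. It gives a class in $H^2(\bJ\backslash X_{\us}^{\leq R})$, which we again denote by $D_i$.

The next proof rests on the fact that the graph of Frobenius behaves modulo $p$ like the graph of a constant map. This is the principle of Fulton's fixed point formula \cite{Fu1}. A specialization to $q=0$ is also used in \cite{ZZ}.

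\begin{prop}\label{propcyc}
For an algebraic datum, the subalgebra of $H^*(\bJ\backslash X^{\leq R}_{\us})$ generated by the $D_i$ has dimension at least $n_R$.
\end{prop}
\begin{proof}
We read galleries backwards, so that $X_{\us}$ consists of galleries from $\Phi(x)$ to $x$. Let $Z$ be the Bott-Samelson variety of the reversed word. We apply Section \ref{secfold} to this word and to $(\theta,o')=(\Phi,\Phi(o))$. A subexpression $\gamma$ of $\us$ with product $u$ gives a reversed subexpression with product $u^{-1}$. Let $C'_\gamma\subseteq Z$ be its cell. Fix $\gamma$ with $u\in\bW^{\leq R}$, and let $(y,r)$ be the pair attached to $u$ in Lemma \ref{lemres}(3). Its size is at most $R$.

{\bf Claim 1.} The galleries in $\Phi(r)C'_\gamma$ start at $\Phi(r)$ and end in $O_r$.

The fixed space of $\Phi u$ is the image under $\Phi$ of that of $u\Phi$. So its point nearest to $\Phi(o)$ is $y'=\Phi(r)^{-1}(y)$. The closure of the chamber defining $C'_\gamma$ contains $y'$. Hence the galleries in $C'_\gamma$ end in $\bG_{y'}u^{-1}\bB/\bB$. The claim follows from $\Phi(r)\bG_{y'}u^{-1}=\bG_y\overline u^{-1}r=\bG_yr$.

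Choose a reduced word $\underline r$ for $r$. Let $V=\bG_y\times^{\bB}Z_{\underline r}$ and $V'=\bG_y\times^{\bB}Z_{\Phi(\underline r)}$. These are towers of $\mathbb P^1$-bundles over a flag variety, of the same dimension $m$. They map onto the closures of $O_r$ and $O_{\Phi(r)}$, isomorphically over these orbits. We have the Frobenius $\Phi:V\to V'$ and its graph $\Gamma=(\Phi,\mathrm{id}):V\to V'\times V$.

{\bf Claim 2.} Let $\beta\in CH_m(V'\times V)$ have direct image $e\,[V']$ in $V'$. Then $\deg\Gamma^*\beta\equiv e\pmod p$.

Both varieties are paved by affine spaces. So we may assume $\beta=\beta_1\times\beta_2$ with $\beta_1\in CH^i(V')$ and $\beta_2\in CH^{m-i}(V)$. Then $\Gamma^*\beta=\Phi^*\beta_1\cdot\beta_2$. If $i=0$, its degree is $e$. If $i>0$, then $e=0$, and $\Phi^*\beta_1$ is divisible by $q^i$.

{\bf Claim 3.} There is a cycle class $c_\gamma$ on a projective scheme over $X_{\us}^{\leq R}$ such that
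$$\deg(f\cap c_\gamma)\equiv\deg(f\cap[\overline{C'_\gamma}])\pmod p$$
for every polynomial $f$ in the $D_i$ with integer coefficients.

Over a dense open $U\subseteq O_{\Phi(r)}$ there is a morphism $g:U\to\bG_y$ with $g(x)\Phi(r)=x$. Let $\mathcal Z\to V'$ be the bundle of galleries starting at the image of a point of $V'$. Translation by $g(x)\Phi(r)$ identifies $\mathcal Z|_U$ with $U\times Z$, compatibly with the $D_i$. By Claim 1, the endpoint defines a morphism $U\times C'_\gamma\to O_r\subseteq V$. Let $\mathcal W\subseteq\mathcal Z\times V$ be the closure of its graph, and let $\varphi:\mathcal W\to V'\times V$ be the projection.

We define $c_\gamma$ as the refined pullback $\Gamma^![\mathcal W]$, see \cite[Chapter 6]{Fu2}. It is a class of dimension $\dim C'_\gamma$ on $\varphi^{-1}(\Gamma(V))$. A point of this scheme gives a gallery from $\Phi(x)$ to $x$ with $x\in\overline{O}_r\subseteq\bX^{\leq R}$, hence a point of $X^{\leq R}_{\us}$. Let $f$ be homogeneous of degree $\dim C'_\gamma$, and put $\beta=\varphi_*(f\cap[\mathcal W])$. Then $\deg(f\cap c_\gamma)=\deg\Gamma^*\beta$. The variety $\mathcal W$ is birational to its image in $\mathcal Z$, and over $U$ this image is $U\times\overline{C'_\gamma}$. So the direct image of $\beta$ in $V'$ is $\deg(f\cap[\overline{C'_\gamma}])\,[V']$. Now Claim 2 applies.

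By Proposition \ref{propfold}(2) there are integral polynomials $f_\gamma$ in the $D_i$ that are dual to the basis $[\overline{C'_\gamma}]$. By Claim 3, the matrix $(\deg(f_{\gamma'}\cap c_\gamma))$ of size $n_R$ is congruent to the identity modulo $p$. It is therefore invertible over $\mathbb Q$. These degrees depend only on the cohomology classes of the $f_{\gamma'}$, so the $n_R$ classes are linearly independent.
\end{proof}

\begin{thm}\label{thmbasic}
Let $\cF$ be a standard kernel and $R\in\mathbb R$.
\begin{enumerate}
\item $H^*(\bJ\backslash\bX^{\leq R},\cF_\Phi)$ is pure with Poincar\'e polynomial $\sum_{u\in\bW^{\leq R}}\wt(C_u,\cF)$.
\item For a finite datum, $H_c^*(\bJ\backslash\bX^{ss},\cF_\Phi)$ is pure with Poincar\'e polynomial $\sum_{z_u(0)=0}\wt(C_u,\cF)$.
\item For an algebraic datum, $H^*(\bJ\backslash X_{\us}^{\leq R})$ is generated by the $D_i$.
\end{enumerate}
\end{thm}
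\begin{proof}
Suppose that (2) is known for the finite data of all relevant pairs of size at most $R$. Then (1) holds for this $R$ by Proposition \ref{propstrat}, (\ref{shapiro}) and Lemma \ref{lemres}. By (\ref{cellcount}), the space $H^*(\bJ\backslash X_{\us}^{\leq R})$ then has dimension $n_R$. So Proposition \ref{propcyc} gives (3) for this $R$.

It remains to prove (2). We use induction on the semisimple rank, and we may assume $\cF=\cF_{\us}$. We may also assume that $o$ is orthogonal to the vectors fixed by $\bW$ and $\Phi$, since otherwise $\bX^{ss}$ and the sum are both empty. Take $R$ slightly smaller than $\|o\|$. Then $\bX^{\leq R}$ is the complement of $\bX^{ss}$, and $\bW^{\leq R}=\{u\mid z_u(0)\neq0\}$.

Let $(y,r)$ be relevant of size at most $R$. Then $y\neq0$. If $y$ were fixed by $\bW$, we would have $r=1$, and both $o$ and $o-y$ would be orthogonal to $y$. This is impossible. So $\overline\bG$ has smaller semisimple rank, and (1) and (3) hold for this $R$ by induction.

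The $D_i$ are defined on all of $X_{\us}$. By (3), the restriction
$$H^*(\bJ\backslash X_{\us})\to H^*(\bJ\backslash X_{\us}^{\leq R})$$
is therefore surjective, and $H_c^*(\bJ\backslash\bX^{ss},\cF_\Phi)$ is its kernel. The kernel is pure by Lemma \ref{lemfin}. Its Poincar\'e polynomial is $(1+\bq)^n-\sum_{z_u(0)\neq0}\wt(C_u,\cF)$. By (\ref{cellcount}) and Proposition \ref{propfold}(1), the sum of $\wt(C_u,\cF)$ over all $u$ is $(1+\bq)^n$. This proves (2).
\end{proof}

For an affine datum, the support of $\cF_\Phi$ lies in $\bX^{\leq R}$ for large $R$, by the finiteness theorem quoted in Section \ref{secnot}. So (1) and (3) also hold for $R=\infty$.

\section{Arbitrary $\sigma$-conjugacy classes}

We return to the notation of the introduction, at first with $K=I$. We may assume that $b$ normalizes $A$, see \cite[Theorem 3.7]{He1} and \cite[\S2]{He2}. Let $\nu_b\in X_*(A)_{\mathbb Q}$ be its Newton cocharacter. With the sign convention of Bruhat and Tits, $b\sigma$ acts on $E$ with translation part $-\nu_b$. Let $M$ be the centralizer of $\nu_b$, and let $N$ be the unipotent group given by the roots positive on $\nu_b$. Its Lie algebra is $\mathfrak n$.

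The map $\Phi(g)=b\sigma(g)b^{-1}$ preserves $M(L)$ and $N(L)$. On $M(L)$ it is the Frobenius of the $F$-form $J_b$ of $M$, and it has a fixed point in the reduced apartment $E_M$ of $M$. By Lang's theorem for the parahoric subgroup of this point, we may assume that $\Phi$ stabilizes an alcove $\fa_M\subset E_M$. If $b$ is basic we can take $\fa_M=\fa$. By Lang's theorem for the torus centralizing $A$, we may also assume that $(b\sigma)^e=(e\nu_b)(t)\,\sigma^e$ for some $e>0$. Weights are taken with respect to powers of $\sigma^e$.

From now on $\bG=M(L)^0$, and $\bW$, $\bX$, $\bJ$ refer to this group. Let ${}^M\tW$ be the set of $r\in\tW$ such that $r\fa$ projects into $\fa_M$. The Iwasawa decomposition reads
$$G(L)/I=\coprod_{r\in{}^M\tW}O_r,\qquad O_r=N(L)\,\bG\,rI/I.$$
The group $J/\bJ$ consists of the $\Phi$-fixed elements of length zero in the Iwahori-Weyl group of $M$, and it permutes the $O_r$ freely. We have the projection $\pi:O_r\to\bX$, $nmr\mapsto m$. The map $b\sigma$ sends $O_r$ to $O_{r'}$, where $r'=b\sigma(r)$.

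Each $r$ gives an affine datum, whose base point is the image of $r(o)$ in $E_M$. For an $I$-equivariant complex $\cF$ with bounded support on $G(L)/I$, put $\cF_b(x)=\cF(x,b\sigma x)$ and $\cF^r=\pi_!(\cF(r,\cdot)|_{O_{r'}})$. Let $X$ be a finite union of closed affine Deligne-Lusztig varieties that contains the support of $\cF_b$. It meets only finitely many $O_r$ modulo $J$, and each $O_r\cap X$ is of finite type modulo $\bJ$. Put $d=\langle2\rho,\nu\rangle$.

\begin{lemma}\label{lemlevi}
\begin{enumerate}
\item If $\cF$ is a right translate of some $\cF_{\us}$ by an element of length zero, then $\cF^r$ is standard.
\item $H^*_c(\bJ\backslash(O_r\cap X),\cF_b)\cong H^{*+2d}(\bJ\backslash\bX,\cF^r_\Phi)(d)$.
\item Let $r$ run through representatives of the $J$-orbits on ${}^M\tW$, and $\overline u$ through the basic elements of $\bW$. Then $u=r^{-1}\overline ur'$ runs exactly once through $\tW\cap[b]$, and $\wt(C_u,\cF)=\wt(C_{\overline u},\cF^r)$.
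\end{enumerate}
\end{lemma}
\begin{proof}
(1) Right translations permute the $O_r$ and commute with $\pi$. So the proof of Lemma \ref{lemres}(1) applies, with the walls of $M$ in place of the walls through $y$.

(2) Let $S$ be the union of Schubert varieties defining $X$. Put $Y_1=O_r\cap X$. Let $Y_2$ be the space of $(m,x')\in\bX\times O_{r'}$ such that $\pi(x')=\Phi(m)$ and the relative position of $(mr,x')$ lies in $S$. By base change, the direct image of $\cF(mr,x')$ with proper support under $Y_2\to\bX$ is $\cF^r_\Phi$. We compare it with $\pi_!\cF_b$.

Let $N_m$ be the stabilizer of the point $mr$ in $N(L)$. The stabilizer of $\Phi(m)r'$ is $\Phi(N_m)$. The relative dimension of $N_m$ over $\Phi(N_m)$ is the sum of the slopes on $\mathfrak n$, which is $d$. Since these slopes are positive, $f(n)=n^{-1}\Phi(n)$ is a bijection of $N(L)$, with inverse $n\mapsto(n\Phi(n)\Phi^2(n)\dotsm)^{-1}$. The Moy-Prasad filtrations along an axis of $b\sigma$ provide bounded open subgroups $N''\lhd N'$, with $N''$ arbitrarily small and $N'$ arbitrarily large, that $\Phi$ maps into themselves. The displayed inverse shows that $f$ induces an automorphism of the variety $N'/N''$.

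Let $\widetilde Y=\{(m,n)\in\bX\times N(L)\mid nmr\in X\}$. It maps to $Y_1$ by $(m,n)\mapsto nmr$, and to $Y_2$ by $(m,n)\mapsto(m,f(n)\Phi(m)r')$. The two pullbacks of $\cF$ agree, because the corresponding pairs of points differ by the action of $n$. Let $I'\lhd I$ be a congruence subgroup acting trivially on $S$. Both maps factor through the quotient $Y$ of $\widetilde Y$ by the groups $N_m^0=N(L)\cap mrI'(mr)^{-1}$.

The map $Y\to Y_1$ is an affine space bundle of rank $c=\dim N_m/N^0_m$. Locally on $\bX$, choose $N'$ large and $N''\subseteq N_m^0\cap\Phi(N_m)$. Then $\widetilde Y/N''$ is an affine space bundle over $Y$ with fibre $N^0_m/N''$. Via $f$ it is also one over $Y_2$, with fibre $\Phi(N_m)/N''$. Hence $Y\to Y_2$ is smooth of relative dimension $c-d$, and its trace map is an isomorphism. The two trace maps give a $\bJ$-equivariant isomorphism $\pi_!\cF_b\cong\cF^r_\Phi[2d](d)$.

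(3) If $\overline u$ is basic, Lang's theorem for the stabilizer of a fixed point shows that $\overline u\Phi$ is $\bG$-conjugate to $\Phi$. So $u\in[b]$. Conversely, suppose that a lift of $u\in\tW$ equals $g^{-1}b\sigma(g)$. Its Newton cocharacter $g^{-1}\nu_bg$ factors through $A$, and is therefore conjugate to $\nu_b$ under $\tW$. So $g=m\dot r$ with $m\in\bG$ and $\dot r$ a lift of some $r\in{}^M\tW$. Then $\overline u=rur'^{-1}$ is represented by $m^{-1}\Phi(m)$, and is a basic element of $\bW$. If $r_1$ and $r_2$ lead to the same $u$, then $r_1r_2^{-1}$ fixes $\nu_b$ and $\fa_M$, so it is an element of length zero for $M$. Comparing the two expressions for $u$ modulo $\bW$ shows that it is fixed by $\Phi$. This proves the first assertion.

We have $u\sigma=r^{-1}(\overline ub\sigma)r$. Hence $r(z_u(\eps))$ projects to $z_{\overline u}(\eps)$ in $E_M$. By (\ref{expansion}), it stays at bounded distance from $o+\eps^{-1}\nu_b$. It follows that $rI_ur^{-1}=N(L)\bB_{z_{\overline u}(\eps)}$ for small $\eps$. So $rC_u$ is the preimage of $C_{\overline u}$ in $O_{r'}$.
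\end{proof}

Let $2\rho_N$ be the sum of the roots in $\mathfrak n$. Define $h$ on $G(L)/I$ by $h(O_r)=-\langle2\rho_N,r(o)-o\rangle$. Then $h(jx)=h(x)+v_t(\det(j|\mathfrak n))$ for $j\in J$.

\begin{lemma}\label{lemh}
If $r_1\neq r_2$ and $O_{r_1}$ meets the closure of $O_{r_2}$, then $h(O_{r_1})<h(O_{r_2})$.
\end{lemma}
\begin{proof}
We identify linear forms with vectors. Let $o'\in\fa$, and let $\eta$ be a vector on which the roots of $M$ vanish and those of $N$ are positive. As in Proposition \ref{propstrat}, the distance from $o'_x$ to $o+n\eta$ can only drop when $x$ specializes. Every element of $N(L)$ fixes $o+n\eta$ for large $n$. Letting $n$ tend to infinity gives $\langle\eta,r_1(o')-r_2(o')\rangle\geq0$.

Suppose that equality holds at $(\eta,o')=(2\rho_N,o)$. The left side is affine in each variable and has a local minimum, so it vanishes identically. Thus $r_1r_2^{-1}$ moves every point of $E$ by a vector in the span of the coroots of $M$. It also lies in the affine Weyl group of $G$, since the two orbits are in the same connected component. Hence $r_1r_2^{-1}\in\bW$, and $r_1=r_2$.
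\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let first $K=I$, and let $\cF$ be as in Lemma \ref{lemlevi}(1). By that lemma and Theorem \ref{thmbasic}, each $H_c^*(\bJ\backslash(O_r\cap X),\cF_b)$ is pure. Adding the weight polynomials over the $J$-orbits of $r$ gives
$$\wt(J\backslash X,\cF_b)=\bq^{-d}\sum_{u\in\tW\cap[b]}\wt(C_u,\cF).$$
If we take one reduced word for each element of $\tW$, the stalks of these $\cF$ form a unitriangular matrix. By linearity, the identity holds for all $\cF$. For the constant sheaf on a Schubert cell it reads $\wt(J\backslash X_w(b),\Ql)=Q_{w,b}$. This proves (1).

By the decomposition theorem \cite{BBD}, $IC_w$ is a direct summand over $\overline k$ of the $\cF$ given by a reduced word for $w$. As a mixed complex it is a subquotient for the perverse filtration. So the groups $H_c^*(\bJ\backslash(O_r\cap X),IC_w)$ are pure, and their Poincar\'e polynomials add up to $\sum_vP_{v,w}Q_{v,b}$.

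If $b$ is basic, the $O_r$ are the connected components of $G(L)/I$, and (2) follows. At most one $J$-orbit of them meets $X_{\leq w}(b)$. The $D_i$ are pullbacks of $I$-equivariant classes on the Bott-Samelson variety. So Theorem \ref{thmbasic}(3) gives the surjectivity in (3) for $\cF$, and hence for its summand $IC_w$.

Now let $b$ be non-basic. We use the argument behind the Novikov inequalities. Rescale $h$ so that the shifts caused by $J$ are exactly the integers. By Lemma \ref{lemh}, the sets $\{h\geq n\}$ are open. Let $\mathcal A$ be the direct sum, over $n\in\mathbb Z$, of the extensions by zero of $\Ql$ from these sets. It is a filtered union of constructible $J$-equivariant sheaves on $X$, and we define $\mathbb H^*=H^*(J\backslash X,IC_w\otimes\mathcal A)$ as the corresponding colimit.

The inclusions $\{h\geq n+1\}\subseteq\{h\geq n\}$ define an endomorphism $\bt$ of $\mathcal A$, and the stalks of $\mathcal A$ are free of rank one over $\Ql[\bt]$. Filtering $X$ by strata as in (\ref{shapiro}), with $h$ constant on $Y'$, shows that $\mathbb H^*$ is finitely generated over $\Ql[\bt]$. For each scalar $c$ we have exact sequences
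$$0\to\mathbb H^i/(\bt-c)\to H^i(J\backslash X,IC_w\otimes\mathcal A/(\bt-c))\to\ker(\bt-c\mid\mathbb H^{i+1})\to0.$$

The sheaf $\mathcal A/\bt$ is the sum of the constant sheaves on the sets $\{n\leq h<n+1\}$. By Lemma \ref{lemh}, each level set of $h$ is the topological disjoint union of the $O_r$ it contains. For $c=0$, the middle term is therefore a successive extension of the pure groups $H_c^*(\bJ\backslash(O_r\cap X),IC_w)$, one for each $J$-orbit. In particular it vanishes in odd degrees. It follows that $\mathbb H^*$ has no $\bt$-torsion, and that its graded rank is $\sum_vP_{v,w}Q_{v,b}$.

For $c\neq0$, the sheaf $\mathcal A/(\bt-c)$ is constant with $J$ acting through a character. We obtain $\chi_a$ when $c$ is a certain fixed nonzero power of $a$. Only finitely many $c$ are eigenvalues of $\bt$ on the torsion of $\mathbb H^*$. This proves (2).

Finally let $K$ be arbitrary. The preimage of $X_{\leq w}(b)$ in $G(L)/I$ is the closed variety of the longest element in the double coset $w$, and the intersection complexes correspond. The projection is a bundle with fibre the flag variety $K/I$. Let $R_I$ and $R_K$ be the equivariant cohomology rings of a point for $I$ and $K$. Then $R_I$ is free over $R_K$, of graded rank $|K/I|$. By the Leray-Hirsch theorem, passing to level $I$ tensors the cohomology of each $J$-stable subset with $R_I$ over $R_K$. This gives (1) and (2).

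On the Schubert variety, passing to level $I$ tensors with $R_I$ on both sides. The two copies of $R_I$ have the same image under the pullback, since the two torsors differ by Frobenius. Hence the cokernel of the map in (3) becomes zero after tensoring with $R_I$ over $R_K$. It is therefore zero.
\end{proof}

\section{Consequences and examples}

\begin{remark}\label{remhecke}
Fix $u,v\in\tW$. The $I_u$-orbits cut $IvI/I$ into finitely many parts, and each part lies in an orbit of a bounded subgroup of $I_u$. This subgroup fixes $z_u(\eps)$ for small $\eps$. Choose such an $\eps$ for which $z_u(\eps)$ lies in an alcove $x\fa$. Then $C_u$ and $xIx^{-1}uI/I$ have the same intersection with $IvI/I$. Hence $|C_u\cap IvI/I|$ is the coefficient of $T_{x^{-1}}$ in the product $T_{x^{-1}u}T_{v^{-1}}$ in the Hecke algebra of $\tW$ with parameter $\bq$. At $\bq=1$ this coefficient is $1$ if $u=v$, and $0$ otherwise.
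\end{remark}

Setting $\bq=1$ in Theorem \ref{main}(2), and writing $P_{u,w}$ for the polynomial of the double coset of $u$, we obtain the following.

\begin{cor}
The sum of the Betti numbers in Theorem \ref{main}(2) is
$$\frac1{\#W_K}\sum_{u\in\tW\cap[b]}P_{u,w}(1).$$
\end{cor}

We now return to the case considered in \cite{V1}. Let $G=GL_h$ and let $b$ be superbasic of length zero. Then $\cB^\Phi$ is the barycentre of $\fa$, and the decomposition of Section \ref{secdec} is the one by $I$-orbits. In the affine Grassmannian these correspond to semi-modules. Let $X_{\leq w}(b)^0$ be the part where $v_t(\det g)=0$. It is a projective scheme.

\begin{cor}\label{corsb}
Let $G=GL_h$, let $b$ be superbasic, and let $K$ be any parahoric subgroup containing $I$. Then $H^*(X_{\leq w}(b)^0,IC_w)$ vanishes in odd degrees and has Poincar\'e polynomial $\sum_{v\leq w}P_{v,w}Q_{v,b}$. If $F=k((t))$, it is a quotient of $H^*_K(S_w,IC_w)$.
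\end{cor}
\begin{proof}
The group $\bJ$ is compact, and $X_{\leq w}(b)=J\times^{\bJ}X_{\leq w}(b)^0$. By (\ref{shapiro}) it is enough to show that $\bJ$ acts trivially on the cohomology. As it acts through a finite quotient, we may check this on $H^*_c(X_v(b)^0)$ for $K=I$. By He's reduction method \cite[\S8]{He1}, this variety is obtained $\bJ$-equivariantly from points by forming $\mathbb A^1$-bundles, $\mathbb G_m$-bundles and unions of strata, up to universal homeomorphism. Each of these steps preserves triviality of the action.
\end{proof}

\begin{ex}
Let $h=2$ and $K=I$. The elements of $\tW\cap[b]$ are the $u=x^{-1}bx$ with $x$ in the affine Weyl group. Such a $u$ has length $2\ell(x)$, and $C_u$ is an affine space of dimension $\ell(x)$ inside $IuI/I$. All $IC_w$ are constant. For $w\in\tW\cap[b]$ of length $2n>0$, the Poincar\'e polynomial of $X_{\leq w}(b)^0$ is thus $1+2\bq+\dots+2\bq^{n-1}+\bq^n$.
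\end{ex}

\begin{ex}\label{exnode}
Let $G=SL_2$, $K=G(\mathcal O_L)$, $b=\mathrm{diag}(t,t^{-1})$ and $\mu=(2,-2)$. Then $X_{\leq\mu}(b)$ consists of the even vertices of the tree at distance at most one from the standard apartment. It is an infinite chain of projective lines, and $t\in J=F^\times$ shifts the chain by one link. The complex $IC_\mu$ is constant. For $\chi_a\neq1$ the only cohomology is a line in degree $2$. For $\chi_a=1$ we get the cohomology of a nodal rational curve, which has $H^1\neq0$. So for non-basic $b$, Theorem \ref{main}(2) fails without the twist.
\end{ex}

\end{document}
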